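\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\uu}{\mathbf u}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ta}{\mathfrak a}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Two dimensional gravity waves with nonlocalized data: long time solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
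We consider two dimensional gravity waves on deep water, with initial data of size $\eps$ in an unweighted Sobolev space. The longest lifespan in the literature is $\eps^{-6}$, and a conjecture of Ifrim and Tataru predicts $\eps^{-8}$. We prove that sufficiently smooth solutions persist, remain small, and keep their energy spectrum up to time $\eps^{-42+\nu}$, for every $\nu>0$. The main tool is a hierarchy of interaction Morawetz estimates, whose frequency cutoffs move with the solution so that they never cut through an envelope soliton.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about an incompressible, irrotational, two dimensional fluid of infinite depth, which moves under gravity below a free surface without surface tension. Small data which decay at infinity lead to global, dispersive solutions. Ai, Ifrim and Tataru \cite{AIT} proved this under almost scale invariant hypotheses, and explained that their smallness condition matches the one for the cubic NLS equation.

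That NLS equation is focusing, and the condition excludes its solitons. Without the decay assumption, arbitrarily small data may contain any number of envelope solitons, of widely different sizes. These do not disperse, and a slow drift toward high frequency would eventually make them steep. We show that no such drift occurs for a very long time. Informally, the result is as follows.

\begin{theorem}
Smooth data of size $\eps$, with no localization, lead to solutions which remain of size $\eps$ almost up to time $\eps^{-42}$.
\end{theorem}

\subsection{The equations}
Let $\eta$ be the surface elevation, $\psi$ the trace of the velocity potential, and $G(\eta)$ the Dirichlet to Neumann operator. With unit gravity the equations are \cite{Za,CS}
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2 .
\end{equation}
The velocity $(V,B)$ on the surface and the Taylor coefficient $\ta$ are given by
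\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,\qquad \ta=1+B_t+VB_x .
\]
The variables $(\eta,\psi)$ are canonical, the Hamiltonian is $\HH=\frac12\int\eta^2+\psi G(\eta)\psi\,dx$, and the momentum $\int\eta\psi_x\,dx$ is conserved. We write
\[
\omega=|D|^{\frac12},\qquad \uu=\eta+i\omega\psi,\qquad \zeta=\psi-T_B\eta ,
\]
where $T$ denotes a paraproduct, so that $\zeta$ is Alinhac's good unknown.

\subsection{Sobolev spaces and earlier results}
The problem is locally well-posed in Sobolev spaces, and a solution continues, with its higher regularity, as long as $\uu$ stays small in $H^s$ for a fixed large $s$; see \cite{Wu97,La,AD2}. For small localized data, Wu \cite{Wu09} proved almost global existence. Global solutions were obtained by Ionescu and Pusateri \cite{IP} and by Alazard and Delort \cite{AD1}, and then at lower regularity in \cite{IT1,AIT}.

For data which are only small in $H^s$, cubic energy estimates give the lifespan $\eps^{-2}$, see \cite{Wu09,AD2,HIT}. This was raised to $\eps^{-3}$ by Wu \cite{Wu20} (and by Berti, Feola and Pusateri \cite{BFP} on the circle), to $\eps^{-4}$ by Zheng \cite{Zh}, and to $\eps^{-6}$ by Deng, Ionescu and Pusateri \cite{DIP}. Ifrim and Tataru \cite{IT3} conjectured the lifespan $\eps^{-8}$ for one dimensional focusing cubic flows, and proved it for Schr\"odinger models. Recently Ifrim, Pineau and Tataru \cite{IPT} obtained global solutions for nonlocalized data in three and higher dimensions. They single out the $\eps^{-8}$ conjecture as the relevant one for \eqref{ww}, and leave it for future work.

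\subsection{Long time solutions and the main result}

\begin{theorem}\label{t:main}
For each $0<\nu\le1$ there is $s_0$ such that the following holds for all integers $s\ge s_0$. Assume that the initial data for \eqref{ww} satisfy
\begin{equation}\label{data}
\|\uu(0)\|_{H^{2s}}\le\eps\ll_{\nu,s}1 .
\end{equation}
Then the solution exists for $|t|\le\eps^{-42+\nu}$, and on this interval
\begin{equation}\label{main}
\|\uu(t)\|_{H^s}\lesssim\eps .
\end{equation}
Moreover, for each $h\in C_0^\infty(\R\setminus\{0\})$,
\begin{equation}\label{spec}
\Big|\|h(D)\uu(t)\|_{L^2}^2-\|h(D)\uu(0)\|_{L^2}^2\Big|\lesssim_h\eps^{2+\nu/200}.
\end{equation}
\end{theorem}

For smooth data this gives the conjectured lifespan, and shows that for water waves it is far from optimal. The theorem applies in particular to wave packets $\uu(0)=aU(ax)e^{ix}$ with any fixed envelope $U\in H^{2s}$, whatever its soliton content. The NLS time scale for these is $a^{-2}$, see \cite{TW}, while the solutions persist up to time $a^{-21+\nu}$.

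We rely on the interaction Morawetz approach to bilinear estimates, uniform with respect to translations, which was developed in \cite{IT2,IT3} after \cite{CKSTT,PV}. Three further ideas are needed.
\begin{enumerate}[label=\roman*)]
\item \emph{Cutoffs adapted to the solution.} A convex envelope identifies the frequency intervals where the wave action is concentrated, and our cutoffs are constant on them. Interactions inside such an interval conserve action and momentum, and so they do not move the envelope.
\item \emph{A hierarchy of estimates.} The Morawetz estimate for a given concentration threshold does not close. However, its errors are bounded by a power of $\eps$ times the same quantity for a larger threshold. After finitely many steps a trivial bound suffices.
\item \emph{A normal form for long waves.} A soliton is coupled to waves of very low frequency. We remove this coupling down to wave numbers of about $\eps^8$.
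\end{enumerate}
The cancellation at the nontrivial four wave resonances, which underlies \cite{BFP,Wu20,DIP}, is not used.

\subsection{On optimality}
We do not prove global existence, nor that the exponent $42$ is sharp, and we make no effort to lower the regularity. The following heuristic explains the exponent.

A bound state of solitons with $L^2$ norm $\eps$ at unit frequency has amplitude $\eps^2$ and width $\eps^{-2}$, and its envelope oscillates with time frequency $\eps^4$. It is therefore resonant with gravity waves of wave number $\kappa\approx\eps^8$. These couple, through their slope, to $\int|\uu|^4dx\approx\eps^6$. The radiated wave has amplitude $\kappa^2\eps^6=\eps^{22}$ and momentum flux $\eps^{44}$, while the bound state has momentum $\eps^2$. Thus $\eps^{-42}$ is the first time at which radiation pressure could change its frequency by order one. This effect is what limits the time in the proof, see \eqref{limit}.

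\section{An overview of the proof}\label{s:over}

We set
\[
\gamma=\nu/100,\qquad n_0=\lceil10^4/\gamma\rceil,\qquad \Lambda=\eps^{-200/s},\qquad r=\eps^{4000}.
\]
We write $A\la B$ if $A\lesssim\Lambda^CB$, where the exponent $C$ depends only on $\gamma$. This absorbs powers of $\log\eps^{-1}$. We take $s$ so large that all such factors are at most $\eps^{-\gamma/2}$, and then take $\eps$ small. For dyadic $\lambda$ let
\[
m_\lambda=\eps^2\min\{\langle\lambda\rangle,\Lambda\}^{-4s}\ge\eps^{802}.
\]
By time reversal we consider only $t\ge0$. On an interval $[0,T]$ with $T\le\eps^{-42+\nu}$ we make the bootstrap assumptions
\begin{equation}\label{boot}
\|\uu\|_{H^s}+\|\eta+i\omega\zeta\|_{H^{s+1}}\le C_0\eps,\qquad
\|P_\lambda\uu\|_{L^2}^2\le C_0m_\lambda\quad(\lambda\ge1).
\end{equation}
They are improved by the following two results.

\begin{proposition}\label{p:high}
Assume \eqref{data} and \eqref{boot}. Then $\|P_{>2\Lambda}(\eta+i\omega\zeta)\|_{H^{s+1}}\le C\eps$ on $[0,T]$, with $C$ independent of $C_0$.
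\end{proposition}

\begin{proposition}\label{p:mid}
Assume \eqref{boot}. Let $1\le\lambda\le\Lambda^4$, and let $h$ be a bump function adapted to $|\xi|\approx\lambda$. Then on $[0,T]$
\[
\Big|\|h(D)\uu(t)\|_{L^2}^2-\|h(D)\uu(0)\|_{L^2}^2\Big|\la\eps^\gamma m_\lambda .
\]
\end{proposition}

Proposition~\ref{p:mid} improves the second bound in \eqref{boot} for $\lambda\le\Lambda^4$, and for larger $\lambda$ an improvement follows from the first bound. Frequencies below one are controlled by $\HH$. Summing over $\lambda\lesssim\Lambda$, and using Proposition~\ref{p:high} and $\|T_B\eta\|_{H^{s+1}}\lesssim\eps^2$, we improve the first bound as well. A continuity argument then gives \eqref{main}. The lower limit $1$ in Proposition~\ref{p:mid} may be replaced by any positive constant, which gives \eqref{spec}.

The two propositions are proved in the following steps.

\medskip
\emph{1. The cubic normal form.} In Section~\ref{s:cubic} we remove the cubic part of $\HH$. The remaining symbols vanish when any one frequency does.

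\emph{2. Energy estimates.} In Section~\ref{s:ee} we prove Proposition~\ref{p:high}, using a weight built from the momentum density of the lower frequencies.

\emph{3. Partial normal form.} In Section~\ref{s:nf} we remove the nonresonant interactions in which all frequencies but one are close together.

\emph{4. Adapted cutoffs.} In Section~\ref{s:cut} we construct the cutoffs and bound their speed.

\emph{5. Bilinear estimates.} In Section~\ref{s:bi} we establish the hierarchy and prove Proposition~\ref{p:mid}.

\subsection*{Notation}
We fix an even bump $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and an even mollifier $\phi_r\ge0$ supported in $[-r,r]$. For an interval $I$, $P_I$ is a smooth multiplier adapted to $I$, and $\tilde P_I$ is a wider one. Along a grid of intervals the $P_I$ are translates of each other and sum to one.

We write $\Av f=\int f(\cdot-y)\,d\pi(y)$ and $\Av(f,g)=\int f(\cdot-y)g(\cdot-y')\,d\pi(y,y')$. The probability measure $\pi$ may change from line to line, and may depend on $\eps$ and on dyadic scales. It never depends on time, on the solution, or on the position of an interval within a dyadic frequency band. We will use three elementary bounds. First,
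\begin{equation}\label{comm}
|[P_I,\varphi]f|\lesssim|I|^{-1}\Av(|\varphi'|,|f|).
\end{equation}
Second, for a grid of intervals of length $\approx d$, Bessel's inequality gives
\begin{equation}\label{sq}
\sum_I|P_If|^2\lesssim(\mathbf S_df)^2:=d\langle d\,\cdot\rangle^{-2}*|f|^2,\qquad
\|\mathbf S_df\|_{L^\infty}\le d^{\frac12}\|f\|_{L^2}.
\end{equation}
Third, if $a$ has bounded variation and is supported in $|\xi|\la1$, then
\begin{equation}\label{bv}
|(\phi_r*a)(D)f|\la\Var(a)\Av|f|,
\end{equation}
because the kernel is $\la\Var(a)\langle y\rangle^{-1}\langle ry\rangle^{-1}$.

\section{The cubic normal form}\label{s:cubic}

\subsection{Multilinear forms}
A \emph{form} of degree $n$ is an expression
\[
F(u)=\int_{\sum\sigma_i\xi_i=0}f(\xi)\prod_{i=1}^n\hat u(\xi_i)^{\sigma_i},
\]
where $\sigma_i=\pm$, a minus sign denotes conjugation, and $f$ is supported in $r\le|\xi_i|\le2\Lambda^5$. We call the factors \emph{legs}. Let $\|f\|_0$ be the total mass of the inverse Fourier transform of $f$ on the hyperplane, and let
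\[
\|F\|=\|f\|_0+\|\nabla f\|_0 .
\]
Thus $F$ is an integral of monomials $\int\prod u^{\sigma_i}(x-y_i)\,dx$ against a kernel whose mass and first moment are $O(\|F\|)$. Since $f$ vanishes at $\xi_i=0$, the quotient $f/\xi_i$ is an average of derivatives of $f$ composed with linear maps. Hence
\begin{equation}\label{soft}
\|f/\xi_i\|_0\lesssim\|F\| .
\end{equation}
Forms will always occur together with their conjugates. The flow of a real functional $F$ is $u_t=-i\omega\nabla F$, with the gradient taken in real $L^2$, and $\{F_1,F_2\}=dF_2[i\omega\nabla F_1]$. The bracket of two forms is a sum of forms with symbols $f_1\,\omega(\xi)f_2$, in which a leg of each has been contracted at frequency $\xi$. When a derivative falls on $\omega$ we use \eqref{soft}, and obtain
\begin{equation}\label{br}
\|\{F_1,F_2\}\|\la\|F_1\|\,\|F_2\| .
\end{equation}

\subsection{The new variables}
We use the transformation of Creamer, Henyey, Schult and Wright \cite{CHSW}, see also \cite{CS2}. Let $H$ be the Hilbert transform, so that $|D|=H\partial_x$, and let $(\tilde\eta,\tilde\psi)=-H(\eta,\psi)$. Define
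\[
x=\alpha+Z(\alpha),\qquad Z(\alpha)=\tilde\eta(x),\qquad\Psi(\alpha)=\tilde\psi(x),\qquad u=Z+i\omega\Psi .
\]
This is canonical, since $\int\Psi\,\delta Z\,d\alpha=\int\psi\,\delta\eta\,dx$. Changing variables in the Fourier integrals gives
\begin{equation}\label{cr}
\hat Z(\kappa)=\int e^{-i\kappa x}\frac{e^{i\kappa\tilde\eta}-1}{i\kappa}\,dx,\qquad
\widehat{\Psi_\alpha}(\kappa)=\int e^{-i\kappa x}e^{i\kappa\tilde\eta}\tilde\psi_x\,dx .
\end{equation}
Let $u_N$ be a smooth frequency truncation of $u$, which agrees with $u$ on $r\le|\xi|\le2N$ and is supported in $r/2\le|\xi|\le4N$.

\begin{proposition}\label{p:cubic}
Assume \eqref{boot}, and let $N=\Lambda^{1/2}$ or $N=\Lambda^5$. Then
\begin{equation}\label{trunc}
\partial_tu_N=-i\omega\Big(u_N+\sum\nabla F(u_N)\Big)+e,\qquad\|e\|_{L^2}\la N^{-s},
\end{equation}
with finitely many forms of degree $4\le n\le n_0$, supported in $|\xi_i|\le2N$, with $\|F\|\la1$. Also,
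\begin{equation}\label{tame}
\|P_\lambda(u+H\uu)\|_{L^2}\la\eps\, m_\lambda^{1/2},\qquad\lambda\lesssim\Lambda^5 .
\end{equation}
\end{proposition}

\begin{proof}
The operator $G(\eta)$ is analytic in $\eta$, see \cite{La}. The change of variables and its inverse are of class $C^{n_0+2}$ if we allow a loss of $O(n_0)$ derivatives. We may therefore expand to degree $n_0$, with remainders $O(\eps^{n_0})$. In \eqref{cr}, each product with output frequency $\lambda$ has a factor with frequency $\gtrsim\lambda$. This gives \eqref{tame}.

\emph{The structure of the terms.} The inverse transformation is
\[
\tilde\eta=\sum_{l\ge0}\frac{(-\partial)^l(Z^{l+1})}{(l+1)!},\qquad
\tilde\psi_x=\sum_{l\ge0}\frac{(-\partial)^l(Z^l\Psi_\alpha)}{l!}.
\]
The Taylor terms of $\int\psi G(\eta)\psi$ are built from $\eta,\psi_x,|D|\psi$ using products, $\partial$ and $|D|$, see \cite{CS}. Hence, in the new variables, the term $\HH_n$ of degree $n\ge3$ is built in the same way from $Z,HZ,\Psi_\alpha,|D|\Psi$. It is quadratic in $\Psi$, because $\int\eta^2=\int Z^2$. With $f=\Psi_\alpha$, the identity $(Hf)^2-f^2=2H(fHf)$ gives
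\[
\HH_3=\tfrac12\int HZ\,\big((Hf)^2-f^2\big)-\int Zf\,Hf=0 .
\]
Let $h$ be the symmetrized symbol of $\HH_n$ in the variables $Z,\Psi_\alpha$. When the signs of the $\xi_i$ are fixed, $h$ is a polynomial in the $\xi_i$ and in the absolute values $|L|$ of their partial sums.

\emph{Vanishing at zero frequency.} We claim that $h\to0$ as any $\xi_i\to0$. By polarization, it suffices to show that
\begin{equation}\label{null}
\hat Z_t-|\kappa|\hat\Psi=o(\kappa),\qquad\hat\Psi_t+\hat Z=o(1)\qquad\text{as }\kappa\to0,
\end{equation}
in each degree of homogeneity, when $\hat Z,\hat\Psi\in C_0^\infty(\R\setminus\{0\})$. Green's formula with the harmonic function $e^{-i\kappa x+|\kappa|y}$ gives the identity of \cite{AFM},
\[
\int e^{-i\kappa x+|\kappa|\eta}(\eta_t+i\sgn\kappa\,\psi_x)\,dx=0 .
\]
We expand it and multiply by $i\sgn\kappa$, to obtain
\[
\widehat{\tilde\eta_t}+i\kappa\int\eta\eta_t=\widehat{\psi_x}+|\kappa|\int\eta\psi_x+o(\kappa).
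\]
Since $H$ is orthogonal, \eqref{cr} shows that the two sides equal $\hat Z_t$ and $|\kappa|\hat\Psi$ up to $o(\kappa)$. Next, \eqref{cr} and the conservation of momentum give $\hat\Psi_t+\hat Z=i\sgn\kappa\,(\hat\psi_t+\hat\eta)+o(1)$. The function $\psi_t+\eta$ has integral zero, since the kinetic energy is invariant under vertical translations. This proves \eqref{null}.

\emph{Truncation.} We replace each $|L|$ by a smooth function at scale $r$, equal to $|L|$ for $|L|\ge r$, and call the new symbol $h_r$. We then cut off all the legs to $r\le|\xi_i|\le2N$. By \eqref{boot} and Bernstein's inequality, the errors in the equation are $\la N^{-s}+r^{1/2}$. After multiplication by a cutoff to $|\xi|\lesssim N$ we have
\[
\|h_r\|_0+\|\nabla h_r\|_0\la1,\qquad\|h_r-h\|_0\la r .
\]
Decompose each leg dyadically, and let $\kappa$ be the smallest frequency. Differentiating the cutoffs, or the factors $|\xi_i|^{1/2}$ carried by the two $\Psi_\alpha$ legs, costs $\kappa^{-1}$. So we need $\|\cdot\|_0\la\kappa$ for each dyadic part. If all the frequencies are $O(\kappa)$, these two factors provide it. Otherwise we move the smallest frequency to zero, compensating with the largest one. The signs do not change, and $h$ vanishes at the endpoint. The fundamental theorem of calculus gives the bound $\la\kappa+r\lesssim\kappa$.
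\end{proof}

From now on we also denote the variable $\alpha$ by $x$.

\subsection{Local action and momentum}
The action density is $|\omega^{-1/2}u|^2$; we use it only at frequencies $1\lesssim|\xi|\la1$. Momentum densities were used to prove local energy decay for water waves in \cite{AlIT}, and we need the following version. Let $\kappa$ range over signed dyadic numbers, with $\sum P_\kappa^2=1$ and $u_\kappa=P_\kappa u$. Fix an even function $\mathsf k\approx\langle x\rangle^{-4}$ of integral one, whose Fourier transform is supported near $0$, and let $\mathsf k_\kappa=|\kappa|\mathsf k(\kappa\,\cdot)$. Set
\[
p(u)=\sum_\kappa\sgn\kappa\ \mathsf k_\kappa*\Re(\bar u_\kappa\,\omega u_\kappa),\qquad
\rho(u)=\sum_\kappa\mathsf k_\kappa*|u_\kappa|^2 .
\]
For the linear flow $u_t=-i\omega u$ we have exactly $\partial_tp+\frac12\partial_x\rho=0$. If $u$ has frequencies in $r/2\le|\xi|\le\lambda\la1$, then
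\begin{equation}\label{prho}
|u|^2\la\rho(u),\qquad|p(u)|\le C\lambda^{\frac12}\rho(u),
\end{equation}
with an absolute constant $C$.

A form $F$ contributes $dF[iSu]$ to the time derivative of $\int\varphi|\omega^{-1/2}u|^2$ or of $\int\varphi\,p(u)$. Here, with $\varphi_\kappa=\mathsf k_\kappa*\varphi$, we have respectively
\[
S=2\omega^{\frac12}\varphi\,\omega^{-\frac12},\qquad
S=\sum_\kappa\sgn\kappa\ \omega P_\kappa(\varphi_\kappa\omega+\omega\varphi_\kappa)P_\kappa .
\]
Let $L=1$ in the first case and $L=D$ in the second. Commuting as in \eqref{comm}, we get
\begin{equation}\label{S}
|Sf-2\varphi Lf|\la\Av(|\varphi'|,|f|).
\end{equation}
Now take a monomial $\int\prod f_i^{\sigma_i}(x-y_i)\,dx$, replace $f_i$ by $\sqrt{-1}\,\varphi Lf_i$, and sum over $i$. If $L=D$ we sum over all legs, and if $L=1$ over a set of legs with $\sum\sigma_i=0$. With $\varphi(x)$ in place of $\varphi(x-y_i)$, the sum would be $-\int\varphi'\prod f_i^{\sigma_i}(x-y_i)\,dx$, respectively zero. Therefore the sum is
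\begin{equation}\label{flux}
\la\langle y\rangle\int\Av|\varphi'|\,\prod(\Av|f_i|)(x-y_i)\,dx .
\end{equation}

\section{The energy estimates}\label{s:ee}

Here we prove Proposition~\ref{p:high}. High frequency waves travel slowly, so each wave of lower frequency passes them only once. We exploit this with a ghost weight, in the sense of Alinhac \cite{Al}. In this section $u^\flat=u_{\Lambda^{1/2}}$, and errors of size $O(\eps^{80})$ are called negligible.

\medskip
\emph{Step 1: The paradifferential system.} Alazard and Delort \cite[Introduction and Proposition 2.4.1]{AD2} showed that
\begin{equation}\label{para}
\eta_t+\partial_x(T_V\eta)-|D|\zeta=f_1,\qquad\zeta_t+T_V\zeta_x+T_\ta\eta=f_2 .
\end{equation}
For small solutions and $\sigma-\frac12>\beta>3$, $2\beta\notin\mathbb N$, the first remainder satisfies
\[
\|f_1\|_{H^{\sigma+\beta-4}}\lesssim\|\omega\psi\|_{C^{\beta-\frac12}}\|\eta\|_{H^\sigma}+\|\eta\|_{C^\beta}\|\omega\psi\|_{H^{\sigma-\frac12}} .
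\]
The second is an explicit sum of Bony remainders and of terms $(T_fT_g-T_{fg})h$, formed from $\eta,\eta_x,V,B,B_x$. By \eqref{boot}, both are $O(\eps^2)$ in $H^{2s-10}$.

Let $(\eta_+,\zeta_+)$ be a smooth projection of $(\eta,\zeta)$ to $\xi\ge\Lambda$, equal to the identity for $\xi\ge2\Lambda$. Commutators with this projection involve only frequencies $\approx\Lambda$ of $(\eta,\zeta)$, which have size $\la\Lambda^{-2s}$. So $(\eta_+,\zeta_+)$ solves \eqref{para} with $|D|=-i\partial_x$, and with sources which are negligible in $H^{s+2}$.

Let $V^\flat,\ta^\flat$ be the Taylor polynomials of $V,\ta$ in $u$, evaluated at $u^\flat$. They have frequency $O(\Lambda^{1/2})$, so their paraproducts act on $(\eta_+,\zeta_+)$ as products. The differences $V^\sharp=V-V^\flat$ and $\ta^\sharp=\ta-\ta^\flat$, and their time derivatives, are $O(\eps^{90})$ in $C^2$. Set
\[
D_t=\partial_t+V^\flat\partial_x,\qquad\DD=\ta^\flat\partial_x,\qquad q=D_t\log\ta^\flat-V^\flat_x ,
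\]
so that $[D_t,\DD]=q\DD$. At the linear level $\ta=1-|D|\eta$, hence $\ta_t=\psi_{xx}=V_x$, and $q$ has no linear part. By \eqref{trunc} and \eqref{prho}, up to an $O(\eps^{90})$ error, $\ta^\flat q$ is $\la\Av\rho$, where $\rho=\rho(u^\flat)$. Both parts have frequency $O(\Lambda^{1/2})$.

\medskip
\emph{Step 2: The weight.} We apply \eqref{S} and \eqref{flux} to \eqref{trunc}, with arbitrary $\varphi$. By duality, $p=p(u^\flat)$ satisfies
\[
\partial_tp+\partial_x(\tfrac12\rho+\rho')=O_{L^1}(\eps^{90}),\qquad|\rho'|\la\eps^2\Av\rho .
\]
Choose one probability measure $\pi$ which serves for this average and for the one in Step 1. Let $\varpi=\sum_{l\ge0}2^{-l}\pi^{*l}$, and define
\[
g=\varpi*\rho,\qquad\varphi=1+\eps^{-1}\int_{-\infty}^x\varpi*p .
\]
Then $\rho\le g$, $\pi*g\le2g$ and $g(x+y)\lesssim\langle\Lambda^{1/2}y\rangle^4g(x)$. The last bound shows that a function with frequency $O(\Lambda^{1/2})$ which is bounded by $g$ has $l$-th derivative $O(\Lambda^{l/2}g)$. We have $\|\varphi-1\|_{C^1}\la\eps$ and $|\varphi_x|\lesssim\eps^{-1}\Lambda^{1/4}g$. For any fixed constant $C$, up to a negligible error in $C^1$,
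\begin{equation}\label{ghost}
D_t\varphi+Cq\varphi=-\eps^{-1}f,\qquad\text{where}\quad\tfrac14g\le f\le g,\quad|\partial^lf|\lesssim_l\Lambda^{l/2}g .
\end{equation}
For such $f$ we have $\|P_\lambda\sqrt f\|_{L^\infty}\lesssim(\Lambda^{1/2}/\lambda)^s$. So if $h$ has frequencies in $[\Lambda/2,\infty)$, the part of $\sqrt f\,h$ with frequencies $\xi<\Lambda/4$ is $O(\eps^{95}\|h\|_{L^2})$ in $H^1$. It follows that
\begin{equation}\label{gard}
\begin{aligned}
\int f\,\Im(\bar hh_x)&\ge\frac\Lambda4\int f|h|^2-\eps^{90}\|h\|_{L^2}^2,\\
\Lambda\|\sqrt g\,h\|_{L^2}&\lesssim\|\sqrt g\,h_x\|_{L^2}+\eps^{90}\|h\|_{L^2}.
\end{aligned}
\end{equation}

\medskip
\emph{Step 3: The energy.} Let $\Theta=\DD^{s+1}(\ta^\flat\eta_+)$ and $\Xi=\DD^{s+1}\zeta_+$. We commute $\DD^{s+1}$ with the system. The commutators with $T_{V^\sharp}\partial_x$ and $T_{\ta^\sharp}$ lose no derivatives and are negligible. Up to negligible errors in $L^2\times H^{1/2}$ we obtain
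\[
\begin{aligned}
(D_t+T_{V^\sharp}\partial_x)\Theta+i\DD\Xi&=\sum_{l\le s+1}q_l\,\DD^l(\ta^\flat\eta_+),\\
(D_t+T_{V^\sharp}\partial_x)\Xi+(1+T_{\ta^\sharp/\ta^\flat})\Theta&=\sum_{l\le s+1}q_l'\,\DD^l\zeta_+ ,
\end{aligned}
\]
where $q_l,q_l'$ are constant multiples of $\DD^{s+1-l}q$. Define
\[
E=\int\frac{\varphi}{\ta^\flat}\Re\big(\bar\Theta\,(1+T_{\ta^\sharp/\ta^\flat})\Theta\big)+\varphi\,\Im(\bar\Xi\,\Xi_x)\,dx
\approx\|\eta_+\|_{H^{s+1}}^2+\|\omega\zeta_+\|_{H^{s+1}}^2 ,
\]
where the constants do not depend on $C_0$. Paraproducts with real coefficients are self-adjoint modulo order $-1$. So the terms containing $V^\sharp$ or $\ta^\sharp$ cancel at top order, and are negligible. An integration by parts gives
\[
\frac{dE}{dt}=\int\frac{D_t\varphi+C_1q\varphi}{\ta^\flat}|\Theta|^2+(D_t\varphi+C_2q\varphi)\Im(\bar\Xi\,\Xi_x)+\varphi_x\Im(\bar\Xi\,\Theta)\,dx+\mathcal L+O(\eps^{80}),
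\]
where $\mathcal L$ comes from the sources with $l\le s$.

Let $\mathcal N=\int g(|\Theta|^2+\Lambda|\Xi|^2)$. In what follows we omit negligible errors. By \eqref{ghost} and \eqref{gard}, the first two terms are at most $-\eps^{-1}\mathcal N/20$. The third is $O(\eps^{-1}\Lambda^{-1/4}\mathcal N)$. In $\mathcal L$ we integrate by parts to remove the derivative from $\Xi$. Each derivative on $q$ costs $\Lambda^{1/2}$, while by \eqref{gard} each missing derivative on the unknown gains $\Lambda^{-1}$. Hence $|\mathcal L|\la\mathcal N$.

We conclude that $dE/dt\lesssim\eps^{80}$. As $T\le\eps^{-42}$ and $\eta,\zeta$ are real, Proposition~\ref{p:high} follows.

\section{The partial normal form}\label{s:nf}

We now take $N=\Lambda^5$ in \eqref{trunc}. Let $j_*=\lceil100/\gamma\rceil$. We fix dyadic constants, depending only on $\gamma$, in the following order:
\[
n_0\ll c^{-1}\ll Q\ll K,\qquad\lambda_j=K^{-2j},\qquad\lambda_*=\lambda_{j_*},\qquad\delta\ll\lambda_*/K,\qquad\ell_0\ll2^{-j_*}\delta/K .
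\]
We also use two small scales, slightly larger than the spectral width of a soliton and the wave number of its radiation:
\[
d_0=\eps^{2-2\gamma},\qquad\kappa_0=\eps^{8-10\gamma}.
\]

Small divisors will make some forms large. This is compensated by Bernstein's inequality, which we keep track of as follows. A \emph{group} is a set of at least three legs whose frequencies are within $O(d_0)$ of each other on the support of the symbol. For a family of disjoint groups, let $\tau$ be the sum of their sizes minus twice their number. A form of degree $n$ is \emph{admissible} if, for some such family and some integer $k\ge0$,
\begin{equation}\label{adm}
\|F\|\la\kappa_0^{-k/2},\qquad n\ge2k+4,\qquad n+\tau\ge4k+4 .
\end{equation}
These conditions imply
\begin{equation}\label{size}
\|F\|\,\eps^nd_0^{\tau/2}\la\eps^{4+\gamma(n-4)},
\end{equation}
and the same holds with $\tau$ replaced by $2k$.

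To estimate a form, we localize the legs of each group to neighboring intervals of length $d_0$, and sum using \eqref{sq}. This replaces each of these legs $f$ by $\mathbf S_{d_0}f$. We then keep a few legs and bound the others in $L^\infty$. If at most two legs of each group are kept, we gain $d_0^{\tau/2}$.

Let $D_i$ denote the diameter of the set $\{\xi_l:l\ne i\}$.

\begin{proposition}\label{p:nf}
There is a change of variables $u_N\mapsto v$, preserving the frequency range, such that $\|P_\lambda(v-u_N)\|_{L^2}\la\eps\,m_\lambda^{1/2}$ and
\begin{equation}\label{veq}
v_t=-i\omega\Big(v+\sum\nabla F(v)\Big)+e,\qquad\|e\|_{L^2}\le\eps^{900}.
\end{equation}
The sum is finite, and each $F$ is an admissible form of degree at most $n_0$, of one of the following types.
\begin{itemize}
\item[(T)] At each point of the support, either $D_i\ge\delta$ for all $i$, or $|\xi_i|\le3n_0\lambda_*$ for all $i$.
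\item[(C)] We have $\sum\sigma_i=0$, and all the frequencies are within $O(\delta)$ of a point $\xi_*$ with $|\xi_*|\ge\lambda_*$.
\item[(L)] The first $n-1$ legs are as in \emph{(C)}, so $n$ is odd and $|\xi_n|\le nD_n$. The symbol vanishes where $D_n\le d_0$ and $|\xi_n|\ge2\kappa_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We proceed by increasing degree, starting with forms which have $k=\tau=0$. Given a form, choose for each $i$ another leg, with frequency $\xi_*$, and let
\[
\chi_i=\big(1-\chi(\xi_*/\lambda_*)\big)\prod_{l\ne i}\chi\big((\xi_l-\xi_*)/\delta\big).
\]
We use the partition $1=\prod_l(1-\chi_l)+\sum_i\chi_i\prod_{l<i}(1-\chi_l)$. Its first term gives a form of type (T). On the $i$-th term, let $b=-\sigma_i\sum_{l\ne i}\sigma_l$, so that $\xi_i=b\xi_*+O(\delta)$, and let $\Omega=\sum\sigma_l\omega(\xi_l)$. A symbol $f$ is removed by the time one flow of the generator $\GG$ with symbol $if/\Omega$.

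If $b=1$, the form has type (C). If $b\ne0,1$, then $\Omega$ is smooth and close to $\sigma_i(|b|^{1/2}-b)\omega(\xi_*)\neq0$. We remove this term, with $\|\GG\|\la\|F\|$.

If $b=0$, we remove the part cut out by
\[
\big(1-\chi(\xi_i/\kappa_0)\big)\prod_{l\ne i}\chi\big((\xi_l-\xi_*)/d_0\big),
\]
and the rest has type (L). On this part $|\xi_i|\lesssim d_0$, so by \eqref{soft} the cutoff preserves the bound for $\|F\|$. For $|\xi_i|\approx\kappa\ge\kappa_0$, a Taylor expansion at $\xi_*$ gives
\[
\Omega=\sigma_i|\xi_i|^{\frac12}+O(\kappa+d_0^2),\qquad d_0^2=\eps^\gamma\kappa_0^{1/2}.
\]
The same expansion shows that $\kappa^{1/2}/\Omega$ is smooth at scale $\kappa$ in $\xi_i$, at scale $d_0$ in the differences $\xi_l-\xi_*$, and at unit scale in $\xi_*$. A derivative costs at most $\kappa^{-1}$, which \eqref{soft} again absorbs. Thus $\|\GG\|\la\kappa_0^{-1/2}\|F\|$. For this generator we increase $k$ by one, and use the $n-1$ close legs as the only group, so that $\tau=n-3$.

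In the last case $n$ is odd. It follows that all the generators satisfy
\begin{equation}\label{gen}
\|\GG\|\la\kappa_0^{-k/2},\qquad n\ge2k+3,\qquad n+\tau\ge4k+3 .
\end{equation}
In a bracket the values of $k$ add, by \eqref{br}, and $n=n_1+n_2-2$. If both contracted legs belong to groups, we merge these groups, and $\tau=\tau_1+\tau_2$. Otherwise $\tau\ge\tau_1+\tau_2-1$. So the bracket of a generator with an admissible form is admissible, and has higher degree than both. Since $\{\HH_2,\GG\}$ is minus the removed term, all new terms in the Lie series are admissible.

Finally, \eqref{gen} gives $\|\GG\|\eps^nd_0^{\tau/2}\la\eps^3$. We keep the output leg and one input leg. On a ball of radius $O(\eps)$ in $L^2$, the vector field of $\GG$ then has size $\la\eps^2$ and Lipschitz constant $\la\eps$. So the flows are defined, and have bounded differentials. Keeping the input with the highest frequency gives the bound for $P_\lambda(v-u_N)$. The Taylor remainders are admissible forms of degree above $n_0$ composed with these flows, and by \eqref{size} they can be included in $e$.
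\end{proof}

\subsection*{Localized pieces}
We call the last leg in type (L) \emph{long}, and all other legs \emph{short}. There are always at least $2k+4$ short legs. Forms of types (C) and (L) are called \emph{clusters}.

We decompose each cluster smoothly according to the dyadic size $d\lesssim\delta$ of the diameter of its short frequencies. The part with $d\le r^{1/2}$ is included in $e$, by \eqref{sq}. For type (T) we set $d=\delta$. At scale $d$ the kernel has mass $O(\|F\|)$ and first moment $O(\|F\|/d)$.

We then localize each short leg to an interval $J_i$ of a grid with spacing $cd$. The long leg is assigned the interval $J_0=[-10n_0\delta,10n_0\delta]$. The nonzero multilinear forms $\ff$ obtained in this way are called \emph{pieces}. For a cluster piece, $I_\ff$ is an interval of length $\approx d$ which contains a $d$-neighborhood of all its short intervals. At each scale the intervals $I_\ff$ have bounded overlap.

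\begin{lemma}\label{l:multi}
\emph{(a)} Let $\ff$ be a cluster piece, or a piece of type \emph{(T)} with a frequency $\gg n_0\lambda_*$. After relabeling, the pairs $(J_1,J_2)$ and $(J_3,J_4)$ are each separated by $\gg cd$, and each contains a frequency comparable to the largest one. In type \emph{(T)} the separation is at least $3\delta/4$. If $|f_i|\le\Av|\tilde P_{J_i}v|$, then
\[
|\ff(f_1,\dots,f_n)|\la\BB(\ff):=\int|\tilde P_{J_1}v|^2\Av|\tilde P_{J_2}v|^2+|\tilde P_{J_3}v|^2\Av|\tilde P_{J_4}v|^2\,dx .
\]

\emph{(b)} Let $i$ range over the short legs of a cluster, with $L=1$, or over all the legs of any piece, with $L=D$. Consider the pieces at scale $d$ for which $P_W\tilde P_{J_i}=\tilde P_{J_i}$ for these $i$, where $W$ is a given interval. If $|f_i|\le d^{-1}\Av(|\varphi'|,|P_Wv|)$, then
\[
\sum_\ff\Big|\sum_i\ff\big(v,\dots,\sqrt{-1}\,\varphi L\tilde P_{J_i}v+f_i,\dots,v\big)\Big|
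\la\Big(1+\frac d{d_0}\Big)\|P_Wv\|_{L^2}^2\int|\varphi'|\Av|P_Wv|^2dx .
\]

\emph{(c)} Let $\ff$ have type \emph{(L)}, and let $|P_\kappa f|\le|\kappa|\Av|\tilde P_{J_0}v|$ for dyadic $\kappa\in J_0$. Then $|\ff(v,\dots,v,f)|\la\RR(\ff)$. Here $\RR(\ff)=d\,\BB(\ff)$ if $d\gtrsim d_0$, while the pieces with $d\ll d_0$ at frequency $\approx\lambda$ satisfy
\begin{equation}\label{force}
\sum\RR(\ff)\la\kappa_0^2\,\eps^2d_0\,m_\lambda^{\frac12}\Big(\int|\tilde P_{J_0}v|^2\Av|\tilde P_\lambda v|^2dx\Big)^{\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
(a) At a point of the support, order the frequencies as $\xi_1\le\dots\le\xi_n$. In types (T) and (C) we take the pairs $(\xi_2,\xi_n)$ and $(\xi_1,\xi_{n-1})$, whose separations are $D_1$ and $D_n$. In type (T) these are at least $\delta$. In type (C) they are $\gtrsim d/n$, because $\sum\sigma_i=\sum\sigma_i\xi_i=0$. The two largest $|\xi_i|$ are comparable, and so each pair contains such a frequency. In type (L) we pair the two extreme short legs, and pair the long leg with a third short one.

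We keep these four legs and apply the Cauchy--Schwarz inequality. If $d\gg d_0$, at most two of them lie in any group, so we gain $d_0^{\tau/2}$. If $d\lesssim d_0$, each of the other $n-4\ge2k$ legs gains $d_0^{1/2}$ by Bernstein's inequality. In both cases \eqref{size} bounds the coefficient by $\la1$.

(b) If $d\gg d_0$ we first localize the groups to intervals of length $d_0$. We commute $\varphi$ through the projections using \eqref{comm}, and apply \eqref{flux}. In each resulting term one leg is bounded by $\min\{d,d_0\}^{-1}\Av(|\varphi'|,|P_Wv|)$. The other legs retain their projections. Among them are at least three short legs, and at least two legs of each group, so \eqref{sq} takes care of all the sums.

We use the gain $d_0^{1/2}$ from $\min\{\tau,2k\}$ of these legs if $d\gg d_0$, and from $2k$ of them otherwise. At least three short legs remain. We keep one, and bound two by $d^{1/2}\|P_Wv\|_{L^2}$. The claim follows from \eqref{size}.

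(c) Only $|\kappa|\lesssim d$ contribute, so the first case follows from (a). If $d\ll d_0$ then $|\kappa|\lesssim\kappa_0$. One factor $\kappa_0$ comes from $f$, and another from \eqref{soft}. We sum over the pieces using \eqref{sq}. We then pair one short leg with the long leg, bound another in $L^2$, and bound the remaining $n-3$ by $\eps d_0^{1/2}$. Since $n-5\ge2k$, we have $\|F\|(\eps d_0^{1/2})^{n-5}\la1$, and \eqref{force} follows.
\end{proof}

\section{Frequency cutoffs adapted to the solution}\label{s:cut}

\subsection{The bilinear norms}
With a unitary Fourier transform, the regularized action spectrum is the measure
\[
\mu=\phi_r*\big(1_{|\xi|\ge\lambda_*}|\xi|^{-\frac12}|\hat v|^2\big)\,d\xi .
\]
For $0\le j\le j_*$ let $\theta_j=K^{2j}\eps^\gamma$. An interval $I$ with center $\xi_I$ is \emph{$j$-light} at time $t$ if
\[
\mu([\xi_I-R,\xi_I+R])\le\theta_jR\qquad\text{for all }R\ge|I| .
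\]
We measure the interactions of nearby frequencies by
\[
X_j=\sup\frac{\ell}{m_\lambda}\int_0^T\sum_{I\ j\text{-light}}\int|P_Iv(x)|^2|P_{I+q\ell}v(x+h)|^2\,dx\,dt .
\]
The supremum is over $h\in\R$, dyadic $\lambda\ge\lambda_j$, dyadic $\ell\le\delta Q^{-1/2}$, and integers $Q\le|q|\le8Q$. The sum is over grid intervals of length $\ell$ in $\lambda\le|\xi|\le2\lambda$. For separated frequencies we use
\[
Y_j=\sup\frac1{\eps^2m_\lambda}\int_0^T\!\!\int|P_Iv(x)|^2|P_Jv(x+h)|^2\,dx\,dt .
\]
Here $h\in\R$, and $I,J$ are grid intervals of length $\ell_0$ at distance at least $2^{-j-1}\delta$, with $I$ in a band $\lambda\ge\lambda_j$. Finally we set
\[
M_j=X_j+\eps^\gamma Y_j .
\]
By Bernstein's inequality $M_j\la T$, and the scales $\ell\le r^{1/2}$ contribute $O(rT)$ to $X_j$.

\subsection{The convex envelope}
Fix $j<j_*$, and let $\theta=K\theta_j$. We describe the construction for positive frequencies; negative ones are treated by reflection. Let
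\[
U(\xi)=\int_0^\infty(\xi'-\xi)_+\,d\mu(\xi'),\qquad A(\xi)=\frac{\xi^2}2-\frac{U(\xi)}\theta .
\]
Let $A^c$ be the largest convex minorant of $A$, and define
\[
z=(A^c)',\qquad\Gamma=\{A=A^c\}.
\]
We call the components of the complement of $\Gamma$ \emph{blocks}. This is a one dimensional obstacle problem, and $\theta(1-z')$ is the partial balayage of $\mu$ in the sense of \cite{GS}.

The function $z$ equals $A'$ on $\Gamma$ and is constant on each block. Consequently
\begin{equation}\label{z}
0\le z'\le1,\qquad|z-\xi|\lesssim\eps^2/\theta,\qquad\mu(C)=\theta|C|\quad\text{for each block }C,
\end{equation}
and $\theta(1-z')\,d\xi=\mu$ on $\Gamma$. In particular, blocks are much shorter than $d_0$.

At a point $\xi_0\in\Gamma$ the function $A$ lies above its tangent. Evaluating this at $\xi_0\pm2R$, we get
\begin{equation}\label{light}
\mu([\xi_0-R,\xi_0+R])\le4\theta R,\qquad R>0 .
\end{equation}
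So, as $K\gg Q$, any interval $I$ within distance $Q^2|I|$ of $\Gamma$ is $(j+1)$-light. Conversely, let $I$ be $j$-light and $R\ge|I|$. A block $C$ which meets $[\xi_I-R,\xi_I+R]$ satisfies $\theta|C|\le\theta_j(R+|C|)$, so $|C|\le R$. Hence
\begin{equation}\label{dense}
\int_{|\xi-\xi_I|\le R}(1-z')\,d\xi\le\theta^{-1}\mu([\xi_I-2R,\xi_I+2R])\le2R/K .
\end{equation}

\subsection{The speed of the envelope}
For $\lambda\ge\lambda_j/(2K)$ we collect the errors at frequency $\lambda$ in
\[
\EE_\lambda(t)=\sum_{\text{(T)}}\BB(\ff)+\sum_{I_\ff\cap\Gamma\ne\emptyset}d\,\BB(\ff)+\sum_{\text{(L)}}\RR(\ff)+\eps^{890}.
\]
The first sum is over pieces which have a frequency $\ge\lambda/8$. The other two are over cluster pieces, at all scales, for which $I_\ff$ meets $\lambda/8\le|\xi|\le8\lambda$. A cluster piece lying inside a block enters only through $\RR$.

\begin{lemma}\label{l:speed}
We have
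\begin{equation}\label{EE}
\int_0^T\EE_\lambda\,dt\la m_\lambda(\eps^\gamma+M_{j+1}).
\end{equation}
The function $z$ is Lipschitz in $t$. For almost every $t$, its derivative $z_t$ is constant on each block, and
\begin{equation}\label{zt}
\theta\int_{\lambda/4\le|\xi|\le4\lambda}|z_t|\,d\xi\la\EE_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
There are $\la1$ pieces of type (T). By Lemma~\ref{l:multi}(a), each contributes $\la\eps^2m_\lambda Y_{j+1}$ to the integral.

If $I_\ff$ meets $\Gamma$, we cover each of its pairs of short intervals by $O(1)$ pairs $(I,I+q\ell)$, with $\ell\approx d/Q$ and $Q\le|q|\le8Q$. These intervals are $(j+1)$-light. The averages depend neither on $t$ nor on the position of $I_\ff$, so the total contribution is $\la m_\lambda X_{j+1}$. The pairs containing a long leg are summed using \eqref{sq}, and contribute $\la\eps^2m_\lambda Y_{j+1}$.

This also accounts for $\RR(\ff)$ when $d\gtrsim d_0$, as $I_\ff$ then meets $\Gamma$. By \eqref{force}, the remaining terms contribute
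\begin{equation}\label{limit}
\la\kappa_0^2\,\eps^3d_0\,T^{\frac12}\,m_\lambda Y_{j+1}^{\frac12}
=\eps^{21-22\gamma}\,T^{\frac12}\,m_\lambda Y_{j+1}^{\frac12}\le\eps^\gamma m_\lambda(1+Y_{j+1}).
\end{equation}
This proves \eqref{EE}.

The Lipschitz property follows from the formula
\[
z(\xi)=\sup_{\xi_1<\xi}\ \inf_{\xi_2>\xi}\frac{A(\xi_2)-A(\xi_1)}{\xi_2-\xi_1}.
\]
Thus, for almost every $t$, the derivative $A^c_t$ exists for all $\xi$ and is a primitive of $z_t$. On $\Gamma$ it equals $A_t$, because $A-A^c\ge0$ vanishes there. On each block it is affine, because the set $\{A>A^c\}$ is open in $(t,\xi)$. It therefore suffices to bound the variation of $U_t$ \emph{restricted to $\Gamma$}, on a slightly larger band.

Apart from the contribution of $e$, which is harmless, $U_t(\xi_0)$ is the sum of the functions
\[
g_\ff(\xi_0)=d\ff(v)\big[2i\,\big(\phi_r*(\cdot-\xi_0)_+\big)(D)v\big].
\]
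By \eqref{bv} and Lemma~\ref{l:multi}(a), $|g_\ff'|\la\BB(\ff)$. Also, $g_\ff$ vanishes to the right of all the frequencies of $\ff$. This suffices for type (T).

Let $\ff$ be a cluster piece. For $\xi_0$ in our band and to the left of $I_\ff$, the symbol of $\ff$ is multiplied by a constant times
\[
\sum_{\text{short}}\sigma_i(\xi_i-\xi_0).
\]
This equals $0$ in type (C) and $-\sigma_n\xi_n$ in type (L). So $g_\ff$ is constant on either side of $I_\ff$. If $I_\ff$ meets $\Gamma$, the variation is $\la d\,\BB(\ff)$. Otherwise the variation on $\Gamma$ is the difference of the two constants, which is $0$ in type (C) and $\la\RR(\ff)$ in type (L).
\end{proof}

\section{The bilinear estimates}\label{s:bi}

The main result of this section is the following hierarchy.

\begin{proposition}\label{p:hier}
For $0\le j<j_*$ we have $M_j\la\eps^\gamma(1+M_{j+1})$.
\end{proposition}

We first use it to complete the proof of Theorem~\ref{t:main}.

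\begin{proof}[Proof of Proposition~\ref{p:mid}]
Since $M_{j_*}\la T$ and $\gamma j_*\ge100$, iteration gives $M_1\la\eps^\gamma$. We use the envelope with $j=0$. Let $h$ be a bump function adapted to a band $\xi\approx\lambda$. Then
\[
\int h\,d\mu=\int h''U=\theta\int h+\theta\int h'z-\theta\int h''(A-A^c).
\]
By Lemma~\ref{l:speed}, the second term varies by $\la\eps^\gamma m_\lambda$ on $[0,T]$. On a block $C$ we have
\[
0\le\theta(A-A^c)\le\theta|C|^2=\mu(C)^2/\theta\la\eps\,m_\lambda .
\]
So $\int h\,d\mu$ varies by $\la\eps^\gamma m_\lambda$. We apply this to $|\xi|^{1/2}|h|^2$ on each half line, and return to $\uu$ using Proposition~\ref{p:nf} and \eqref{tame}.
\end{proof}

It remains to prove Proposition~\ref{p:hier}. We fix $j$, and use $\theta,z,\Gamma$ from Section~\ref{s:cut}.

\subsection{Local conservation laws}
Let $r^{1/2}\le\ell\le\delta Q^{-1/2}$ and $y\in\ell\mathbb Z$, with $|y|\approx\lambda\ge\lambda_j/(2K)$. We define
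\[
a_y^0=\chi\Big(\frac{z-y}{5\ell}\Big),\qquad a_y=\phi_r*a_y^0,\qquad w_y=\omega^{-\frac12}a_y(D)v .
\]
Call $y$ \emph{regular} at time $t$ if $\supp a_y$ has length at most $25\ell$. This support meets $\Gamma$, so for regular $y$ we have $\|w_y\|_{L^2}^2\lesssim\theta\ell$ by \eqref{light}. The linear flux $\mathsf j(w_y)$ of $|w_y|^2$ is the bilinear expression with symbol $(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$. For regular $y$ and $\xi_y\in\supp a_y$,
\begin{equation}\label{jw}
\big|\mathsf j(w_y)-\omega'(\xi_y)|w_y|^2\big|\le C\ell\lambda^{-\frac32}\Av|w_y|^2,
\end{equation}
where $C$ is absolute and the average depends only on $\ell$. For the low frequencies we use
\[
a_{lo}^0=\chi\Big(\frac{Kz}{4\lambda_j}\Big),\qquad a_{lo}=\phi_r*a_{lo}^0,\qquad v_{lo}=a_{lo}(D)v .
\]
Let $\Phi$ be the Heaviside function, cut off smoothly at distance $1/r$. Then $\Phi'$ is a Dirac mass up to an $O(r)$ function, and $|\hat\Phi(\xi)|\lesssim(|\xi|+r)^{-1}$.

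\begin{lemma}\label{l:local}
Let $\varphi$ be the convolution of a real function $g\in L^1$ with $\Phi$ or with its reflection.

\emph{(a)} If $y$ is regular, then
\[
\Big|\int\varphi\,\big(\partial_t|w_y|^2+\partial_x\mathsf j(w_y)\big)\Big|
\la\|g\|_{L^1}\EE^y+\theta\ell\int|g|\Av|P_Wv|^2 .
\]
Here $W\supset\supp a_y$ is an interval of length $\ll Q\ell$, and $\sum_{|y|\approx\lambda}\EE^y\la\ell^{-1}\EE_\lambda$.

\emph{(b)} If $g$ has frequency $O(\ell_0)$, then with $W=\{|\xi|\le10\lambda_j/K\}$,
\[
\Big|\int\varphi\,\big(\partial_tp(v_{lo})+\tfrac12\partial_x\rho(v_{lo})\big)\Big|
\la\|g\|_{L^1}\sum_{\lambda\ge\lambda_j/K}\EE_\lambda+\theta\int|g|\Av|P_Wv|^2 .
\]
\end{lemma}

\begin{proof}
Write $a=\phi_r*a^0$ for either cutoff. The contributions of $e$, and of the $O(r)$ part of $\Phi'$, are covered by the term $\eps^{890}$ in $\EE_\lambda$.

\emph{The motion of the cutoff.} Let $\Psi_r=(|\xi|+r)^{-1}$, restricted to $|\xi|\lesssim\Lambda^5$, and let $\tilde\mu=\mu+\Psi_r*\mu$. By Plancherel's theorem and the Cauchy--Schwarz inequality, the term containing $\partial_ta$ is
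\[
\la\|g\|_{L^1}\int|\partial_ta^0|\,d\tilde\mu .
\]
As $\Psi_r$ is even and decreasing, $\tilde\mu$ satisfies \eqref{light} up to a factor $\la1$. So its density is $\la\theta$ on $\Gamma$, and $\tilde\mu(C)\la\theta|C|$ for each block. Since $\partial_ta^0$ is constant on blocks, the integral is $\la\theta\int|\partial_ta^0|\,d\xi$. We have $\sum_y|\partial_ta_y^0|\lesssim\ell^{-1}|z_t|$ and $|\partial_ta^0_{lo}|\lesssim|z_t|$, so \eqref{zt} applies.

It remains to bound the contributions $d\ff(v)[i\,aSav]$ of the pieces.

\emph{Part \emph{(a)}, pieces with $cd\gg\ell$.} These include type (T). A leg contributes only if $J_i$ is near $\supp a$, and then
\[
|aSav|\la\|g\|_{L^1}\Av|\tilde P_{J_i}v|
\]
by \eqref{bv}. So the contribution is $\la\|g\|_{L^1}\BB(\ff)$. As $z'\le1$, each piece occurs for $O(d/\ell)$ values of $y$. For a cluster, $I_\ff$ contains $\supp a$ and hence meets $\Gamma$. These terms go into $\EE^y$.

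\emph{Part \emph{(a)}, pieces with $cd\lesssim\ell$.} These are clusters, and we choose $W$ to contain all the relevant $I_\ff$. Let $a_\ff$ be a value of $a^0$ on $I_\ff$, and let $\Var_\ff$ be the variation of $a^0$ there. For each short leg,
\[
a\tilde P_{J_i}=(a_\ff+a')\tilde P_{J_i},\qquad a'=\phi_r*\big((a^0-a_\ff)1_{I_\ff}\big).
\]
By \eqref{S}, \eqref{comm} and \eqref{bv},
\begin{equation}\label{split}
\tilde P_{J_i}aSav=2a_\ff^2\,\varphi L\tilde P_{J_i}v+f_i+f_i',
\end{equation}
where
\[
|f_i|\la d^{-1}\Av(|\varphi'|,|P_Wv|),\qquad|f_i'|\la\Var_\ff\,\|g\|_{L^1}\Av|\tilde P_{J_i}v| .
\]
For the first two terms in \eqref{split} we use Lemma~\ref{l:multi}(b). By \eqref{light}, $\|P_Wv\|_{L^2}^2\la\min\{\theta\ell,\eps^2\}$. Since $\eps^2/d_0\le\theta$, the coefficient in that lemma is $\la\theta\ell$, as required.

The third term contributes $\la\Var_\ff\|g\|_{L^1}\BB(\ff)$. The variation vanishes unless $I_\ff$ meets $\Gamma$, and its sum over $y$ is $O(d/\ell)$. So these terms also go into $\EE^y$.

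\emph{Part \emph{(b)}.} If a piece of type (T) has all its intervals well inside the region $a=1$, we use \eqref{split} and Lemma~\ref{l:multi}(b), where the coefficient is $\la\eps^2/d_0\le\theta$. Any other piece of type (T) has a frequency $\ge\lambda_j/K$. Since $S$ shifts frequencies by only $O(\ell_0)$, its contribution is $\la\|g\|_{L^1}\BB(\ff)$.

For the short legs of a cluster we use \eqref{split}. They contribute nothing if $a^0=0$ on $I_\ff$, and otherwise $I_\ff\subset W$. If there is a long leg, we split its contribution with weights $a_\ff^2$ and $1-a_\ff^2$. The first part completes the sum over all legs which is needed in Lemma~\ref{l:multi}(b). The second part is $\la\|g\|_{L^1}\RR(\ff)$, because
\[
|P_\kappa Sav|\lesssim|\kappa|\,\|g\|_{L^1}\Av|\tilde P_{J_0}v| .
\]
Finally $\Var_\ff\lesssim d$, and it vanishes unless $I_\ff$ meets $\Gamma$. Both $\Var_\ff$ and $1-a_\ff^2$ vanish for pieces below frequency $\lambda_j/K$, so these errors are contained in the stated sum.
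\end{proof}

\subsection{The interaction Morawetz identities}
For densities $g_1,g_2$ with linear fluxes $\mathsf j_1,\mathsf j_2$, set
\[
\mathcal I_h(g_1,g_2)=\iint\Phi(x-x'+h)\,g_1(x)g_2(x')\,dx\,dx' .
\]
Then $|\mathcal I_h|\le\|g_1\|_{L^1}\|g_2\|_{L^1}$, and
\begin{equation}\label{mor}
\frac d{dt}\mathcal I_h=\int\mathsf j_1(x)g_2(x+h)-g_1(x)\mathsf j_2(x+h)\,dx+\mathrm{Err}.
\end{equation}
The error consists of a harmless $O(r)$ term and of two expressions as in Lemma~\ref{l:local}, in which $g$ is a translate of the other density. We apply \eqref{mor} in three cases.

\medskip
\emph{Case 1: Nearby frequencies.} Fix $\lambda,\ell,q$ as in the definition of $X_j$, with $\ell\ge r^{1/2}$, and fix a half line. For $|y|\approx\lambda$ let $y'=y+q\ell$ and
\[
\beta_y=\chi\Big(\frac1\ell\int\chi\Big(\frac{z-y}{10Q\ell}\Big)(1-z')\,d\xi\Big).
\]
Where $\beta_y\ne0$, the function $z(\xi)-\xi$ oscillates by at most $2\ell$ on the set $|z-y|\le10Q\ell$. So $y$ and $y'$ are regular, and their supports are at distance $\approx Q\ell$.

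If $I$ is $j$-light, take $y\in\ell\mathbb Z$ nearest to $z(\xi_I)$. By \eqref{dense} we have $\beta_y=1$, $a_yP_I=P_I$ and $a_{y'}P_{I+q\ell}=P_{I+q\ell}$. Each $y$ arises from $O(1)$ intervals $I$. It therefore suffices to estimate
\[
\mathcal X=\sup_h\ \ell\int_0^T\sum_y\beta_y\int|w_y(x)|^2|w_{y'}(x+h)|^2\,dx\,dt .
\]

We differentiate the functional $\sum_y\beta_y\,\mathcal I_h(|w_y|^2,|w_{y'}|^2)$, whose size is $\la\eps^2m_\lambda$. The difference $\omega'(\xi_y)-\omega'(\xi_{y'})$ has a fixed sign and size $\approx Q\ell\lambda^{-3/2}$. Since $Q$ is large, the errors in \eqref{jw} are absorbed after taking the supremum in $h$.

Both densities have mass $O(\theta\ell)$. So the terms $\EE^y$ in Lemma~\ref{l:local}(a) add up to $\la\theta\EE_\lambda$. The same holds for the terms containing $\partial_t\beta_y$, by \eqref{zt} and the bound $\sum_y|\partial_t\beta_y|\lesssim\ell^{-2}\int|z_t|\,d\xi$.

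The last term in Lemma~\ref{l:local}(a) pairs $W$ with the support of the other cutoff. These sets meet $\Gamma$ and are at distance $\approx Q\ell$. They are thus covered by $O(1)$ of the pairs which define $X_{j+1}$, each pair being used $O(1)$ times. With \eqref{EE} we obtain
\[
\mathcal X\la m_\lambda\big(\eps^2+\theta(\eps^\gamma+M_{j+1})+\theta X_{j+1}\big).
\]
Since $\theta\approx\eps^\gamma$, this gives
\begin{equation}\label{X}
X_j\la\eps^\gamma(1+M_{j+1}).
\end{equation}

\medskip
\emph{Case 2: Separated frequencies.} Let $I,J$ be as in the definition of $Y_j$, with $J$ in a band $\lambda'\ge\lambda_j/K$. Take $\ell=\ell_0$, and let $y,y'$ be endpoints of $I,J$. By \eqref{z}, they are regular at all times, and $a_yP_I=P_I$, $a_{y'}P_J=P_J$. The two group velocities differ by $\gg\ell_0\min\{\lambda,\lambda'\}^{-3/2}$, so we can absorb the errors in \eqref{jw} as before. The enlarged intervals $W$ are still separated by $2^{-j-2}\delta$. Hence \eqref{mor}, Lemma~\ref{l:local}(a) and \eqref{EE} give
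\begin{equation}\label{Y}
\sup_h\int_0^T\!\!\int|P_Iv(x)|^2|P_Jv(x+h)|^2\,dx\,dt\la\eps^2m_\lambda\,(1+M_{j+1}+\theta Y_{j+1}).
\end{equation}

\medskip
\emph{Case 3: Low frequencies.} Now let $J\subset\{|\xi|\le\lambda_j/K\}$. We use $g_1=|w_y|^2$ as in Case~2, and $g_2=p(v_{lo})$. Their $L^1$ norms are $\la m_\lambda$ and $\la\eps^2$. By \eqref{prho} and \eqref{jw},
\[
|p(v_{lo})|\le C(\lambda_j/K)^{\frac12}\rho(v_{lo}),\qquad|\mathsf j(w_y)|\le C\lambda_j^{-\frac12}\Av|w_y|^2 .
\]
Since $K$ is large, the term $\frac12|w_y|^2\rho(v_{lo})$ dominates in \eqref{mor}, once we take the supremum in $h$. We estimate the errors using both parts of Lemma~\ref{l:local}, together with \eqref{EE} and $\sum_{\lambda'\la1}m_{\lambda'}\la\eps^2$. Finally $|P_Jv|^2\la\Av\rho(v_{lo})$ by \eqref{prho}, and we arrive again at \eqref{Y}.

\medskip
Cases 2 and 3 give $Y_j\la1+M_{j+1}$. Together with \eqref{X}, this proves Proposition~\ref{p:hier}, and with it Theorem~\ref{t:main}.

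\end{document}
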